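\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\def\FF{\mathbb{F}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}\def\Aff{\mathbb{A}}\def\Gm{\mathbb{G}_m}
\def\F{\mathcal{F}}\def\G{\mathcal{G}}\def\cS{\mathcal{S}}\def\I{\mathcal{I}}
\def\cA{\mathcal{A}}\def\Y{\mathcal{Y}}\def\h{\mathbf{h}}
\def\AGL{\mathrm{AGL}_1(\FF_p)}\def\aut{\mathrm{aut}}\def\Aut{\mathrm{Aut}}
\def\Hom{\mathrm{Hom}}\def\Mass{\mathrm{Mass}}\def\Hur{\mathrm{Hur}}

\title[Simple poles, Brauer trees, and wild covers]{Differentials with simple poles, Brauer trees, and wild covers of the line}
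\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime dividing the order of a finite group $G$ exactly once. We prove that the signed character degrees of the principal $p$-block are, up to an explicit factor, the residues of a differential $d\lambda/S(\lambda)$, where $S$ is a monic polynomial with integer coefficients whose roots lie in the character fields. A twisted statement holds for the other blocks. Thus a product formula known for groups of Lie type holds for all such groups. The proof does not use the classification: $S$ is obtained by Lagrange inversion from the numbers of étale $G$-covers of the affine line in characteristic $p$. For the symmetric group we get a higher genus version of the Eichler--Deuring mass formula. These masses are polynomials, and their constant terms give the Masur--Veech volumes of minimal strata and Sauvaget's virtual volumes of strata with one zero and simple poles.
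\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Differentials with one zero and simple poles}
Fix $g\geq 0$ and $m\in\{0,2,3,\ldots\}$ such that $k=2g-1+m$ is positive. Consider the differentials on curves of genus $g$ with $m$ labeled simple poles and one zero, of order $k-1$. Let $a_{g,m}$ be the top self-intersection of $\mathcal O(1)$ on the closure of the projectivized stratum. For $m=0$, the Masur--Veech volume of the stratum is $2(2i\pi)^{2g}a_{g,0}/(2g-1)!$ by~\cite{Sau18,CMSZ}. For $m\geq2$, this is the number $a((k),(m))$ through which Sauvaget defines the virtual volume~\cite{Sau25}. Put
$$
\cS(z)=\frac{\sinh(z/2)}{z/2},\quad \F=1+\sum_{g\geq1}(2g-1)a_{g,0}z^{2g},\quad \G_m=\sum_{g\geq0}(2g-1+m)a_{g,m}z^{2g}.
$$
With brackets denoting coefficients, the parts of degree $0$ and $1$ in the $t$-variables of~\cite[Theorem~1.5]{Sau25} read
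\begin{equation}\label{for:sau}
[z^{2g}]\,\F^{2g}=(2g)!\,[z^{2g}]\,\cS^{-1},\qquad [z^{2g}]\,\G_m\F^{k}=k!\,[z^{2g}]\,\cS^{-1}.
\end{equation}

In genus $0$ the differentials have the form $d\lambda/S(\lambda)$ with $S$ a polynomial, and $a_{0,m}=(m-2)!$ counts those with given general residues~\cite{GT}. When the residues are integers, they are the logarithmic derivatives of Belyi functions, and it is exceptional for one of them to be defined over $\QQ$ (see~\cite{PZ}). Our main theorem says that finite groups produce such exceptions systematically. The formulas~\eqref{for:sau} will reappear when we apply it to the symmetric group $S_p$ and set $p=0$.

\subsection{Character degrees as residues}
Let $G$ be a finite group and $p$ an odd prime dividing $|G|$ exactly once. Fix a subgroup $D$ of order $p$, with centralizer $Z=D\times Z'$ and normalizer $N=D\rtimes H$.

A $p$-block $B$ of positive defect corresponds to the $N$-orbit of an irreducible character $\xi$ of $Z'$. Let $e$ be the index of $Z$ in the stabilizer of $\xi$, and let $\vartheta$ be an irreducible character of $H=N/D$ lying above $\xi$. Since $H/Z'$ is cyclic, $\vartheta$ vanishes outside this stabilizer and restricts on $Z'$ to the sum of the conjugates of $\xi$. For the principal block we take $\xi=1$ and $\vartheta=1$. Put
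$$\ell=(p-1)/e,\qquad \kappa=\xi(1)\,|G:Z|.$$
We use the following facts from Brauer's theory~\cite{Bra,Dad}.
\begin{itemize}
\item[(B1)] The irreducible characters of $B$ are distributed among the $e+1$ vertices of the Brauer tree. One vertex carries $\ell$ characters, which agree on $p$-regular elements, and each other vertex carries one. We write $\chi_v$ for a character carried by $v$.
\item[(B2)] There are signs $\varepsilon_v$ such that the sum of the characters carried by $v$ takes the value $\varepsilon_v\vartheta(c)$ at $xc$, for all $x\in D\setminus\{1\}$ and $c\in Z'$.
\item[(B3)] On $p$-regular elements, $\sum_v\varepsilon_v\chi_v=0$ is the only linear relation among the $\chi_v$.
\end{itemize}
If $e=1$ all characters of $B$ have the same degree, so we assume $e\geq2$.

\begin{theorem}\label{thm1}
There is an element $\mathsf z$ in the center of $\QQ(\vartheta)[G]$ such that the numbers $\lambda_v=\chi_v(\mathsf z)/\chi_v(1)$ are algebraic integers, the polynomial $S=\prod_v(\lambda-\lambda_v)$ has coefficients in $\QQ(\vartheta)$, and for every vertex $v$
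\begin{equation}\label{for:thm1}
\prod_{w\neq v}(\lambda_v-\lambda_w)=\frac{\varepsilon_v\,\kappa}{\chi_v(1)}.
\end{equation}
In particular, for the principal block we have $S\in\ZZ[\lambda]$ and $\lambda_v\in\QQ(\chi_v)$.
\end{theorem}

Equivalently, $\kappa\,d\lambda/S$ has residues $\varepsilon_v\chi_v(1)$. For the principal block, the Belyi function $\prod_v(\lambda-\lambda_v)^{\varepsilon_v\chi_v(1)}$ is therefore defined over $\QQ$. Here are solutions of~\eqref{for:thm1} for the Mathieu group $M_{11}$:
$$
\begin{array}{c|cccc}
p=11,\ \kappa=720&&&&\\
\varepsilon_v\chi_v(1)&1&-10,\ \ 45&-10,\ -10&-16\\
\lambda_v&5&3,\ \ 1&1\pm\sqrt{-2}&0\\ \hline
p=5,\ \kappa=1584&&&&\\
\varepsilon_v\chi_v(1)&1&11&16,\ 16&-44\\
\lambda_v&5&-3&\tfrac12(-1\pm\sqrt{-11})&-1
\end{array}
$$
The equations involve only the degrees, yet the solutions exhibit the fields $\QQ(\sqrt{-2})$ and $\QQ(\sqrt{-11})$ of the two pairs of conjugate characters.

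\begin{remark}
For unipotent characters of groups of Lie type, formulas of the shape~\eqref{for:thm1} are known. The $\lambda_v$ are then eigenvalues of Frobenius on the cohomology of a Coxeter variety~\cite{Lus} or, more generally, parameters of a cyclotomic Hecke algebra of a cyclic group~\cite{BM,Cra}. We recall that similar coincidences were observed numerically for sporadic groups around the time of~\cite{BM} and attributed to M.~Schönert, but we cannot give a precise reference. For a principal block with degrees $1,d,d+1$, the theorem says that $|G:Z|/d(d+1)$ is a square; relations of this kind go back to Brauer's counting of involutions. We know of no earlier general statement for $e\geq3$.
\end{remark}

\subsection{Counting wild covers}
We construct $S$ from covers of the line. Let $\FF$ be an algebraically closed field of characteristic $p$ and of infinite transcendence degree. Let $\Pi$ be the étale fundamental group of $\Gm=\mathrm{Spec}\,\FF[y^{\pm1}]$, and let $\I$ be the absolute Galois group of $\FF((1/y))$, with its map to $\Pi$. We fix a compatible system of roots of unity $\zeta_j$. It defines the monodromy at $0$ of a cover that is tame there. We also choose $\gamma\in\I$ multiplying $y^{1/j}$ by $\zeta_j$ for all $j$ prime to $p$.

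For $0<h<2p$ with $h\neq p$, consider the degree $p$ extension $\FF((t))$ of $\FF((1/y))$ given by
$$y=t^{-p}+t^{h-p}.$$
For a suitable numbering of the conjugates of $t$, the action of $\I$ on them is a morphism $\rho_h\colon\I\to\AGL$. The group $N$ also acts by affine maps on $N/H\simeq\FF_p$. Put $\aut(h)=p$ if $p-1$ divides $h$, and $\aut(h)=1$ otherwise.

\begin{definition}
For a $p$-regular conjugacy class $C$, let $\Hom_h(C)$ be the set of continuous morphisms $\psi\colon\Pi\to G$ that are tame at $0$ with monodromy in $C$, send $\I$ into $N$, and induce $\rho_h$ on $N/H$. We set
$$
\nu_h(C)=\frac{1}{\aut(h)}\sum_{\psi\in\Hom_h(C)}\frac{\vartheta(\psi(\gamma))}{\vartheta(1)}.
$$
For $h>p$ we only use the trivial class, and we write $\nu_h=\nu_h(\{1\})$.
\end{definition}

These sums are finite by Lemma~\ref{lem:nu}. For the principal block, $\nu_h$ simply counts étale $G$-covers of $\Aff^1$, connected or not, with upper ramification jump $h/(p-1)$. Let $U=X+O(1/X)$ be the inverse of the series
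\begin{equation}\label{for:X}
X=U+\sum_{k=1}^{p-1}\nu_{p+k}\,U^{-k},
\end{equation}
and let $\Phi_h(X)$ be the polynomial part of $U^h$.

\begin{theorem}\label{thm2}
The numbers $\lambda_v$ of Theorem~\ref{thm1} can be chosen so that
$$X^{\ell-1}\Phi_p(X)=\prod_v(X^\ell-\lambda_v).$$
Moreover, let $C\neq\{1\}$ be $p$-regular and $0<h<p$. Then $\nu_h(C)=0$ unless $\ell$ divides $h$, and in that case
\begin{equation}\label{for:thm2}
\nu_h(C)=\frac{|C|}{p\,\kappa}\sum_v\varepsilon_v\,\chi_v(C)\,\Phi_h\big(\lambda_v^{1/\ell}\big).
\end{equation}
\end{theorem}

\begin{remark}
The degrees determine $S$ only up to finitely many choices. We expect that the plane tree of the Belyi function above is the Brauer tree itself, but we do not prove it. We also prove nothing when $p^2$ divides $|G|$.
\end{remark}

\subsection{Volumes as constant terms}
For $G=S_p$ we can identify $S$ completely. For $g\geq1$, let $\Mass_g(p)$ be the number of pointed curves $(E,x)$ of genus $g$ over $\FF$ such that $E\setminus\{x\}$ is a finite étale cover of $\Aff^1$ of degree $p$. For a vector $\beta$ of $m\geq2$ positive integers with sum $p$, let $\Mass_g(\beta)$ be the number of pointed curves $(E,x,y_1,\ldots,y_m)$ of genus $g$ carrying a function with divisor $\sum\beta_jy_j-px$ that is unramified elsewhere. Each pointed curve has weight $1/|\Aut|$. Put
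$$
\F_p=1+\sum_{0<2g<p}(p+2g-1)\Mass_g(p)z^{2g},\qquad \G_\beta=\sum_{2g+m<p}(2g-1+m)\Mass_g(\beta)z^{2g}.
$$

\begin{theorem}\label{thm3}
For the principal block of $S_p$ we have $\Phi_p=\prod_{|c|\leq(p-1)/2}(X-c)$, the product being over integers. Consequently,
\begin{align}
[z^{2g}]\,\F_p^{\,p+2g}&=\frac{(p+2g)!}{p!}\,[z^{2g}]\,\cS(z)^{p-1}&&\text{if }2g<p,\label{for:thm31}\\
[z^{2g}]\,\G_\beta\,\F_p^{\,k}&=k!\,[z^{2g}]\,\frac{\prod_j\cS(\beta_jz)}{\cS(z)}&&\text{if }k+1=2g+m<p.\label{for:thm32}
\end{align}
In these ranges, $\Mass_g(p)$ is a polynomial in $p$ with constant term $a_{g,0}$, and $\Mass_g(\beta)$ is a polynomial in $\beta$ with constant term $a_{g,m}$.
\end{theorem}

The first polynomials are
$$
\Mass_1(p)=\frac{p-1}{24},\quad \Mass_2(p)=\frac{(p^2-1)(p-3)}{1920},\quad \Mass_1(\beta_1,\beta_2)=\frac{(\beta_1-\beta_2)^2-1}{24}.
$$
The curves counted by $\Mass_1(p)$ are the supersingular elliptic curves~\cite{Zap}, so the first identity is the Eichler--Deuring formula. The second has constant term $1/640$, which gives the volume $\pi^4/120$ of the minimal stratum in genus $2$.

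\subsection{Method and earlier work}
We count $G$-covers in characteristic $0$ with general branch points in two ways: by characters, and by their reduction modulo $p$. The reduction is a rational back-bone with rigid tails, like the degenerations that drive the recursions of~\cite{Sau18,Sau25}. Comparing the two counts identifies an algebra of central characters with the quotient of a polynomial ring in one variable.

Stable reduction of such covers, their tails, and the replacement of tails by standard ones are due to Raynaud~\cite{Ray94,Ray99}. Wewers determined the reductions and lifts of three-point covers~\cite{Wew}, and Bouw--Osserman used these ideas to compute some Hurwitz numbers in characteristic $p$~\cite{BO}. Sections~\ref{sec:local} and~\ref{sec:reduction} follow their approach. The additional ingredients are the count of back-bones for any number of branch points (Section~\ref{sec:backbone}) and the comparison of algebras (Section~\ref{sec:block}).

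\section{Wild covers and their lifts}\label{sec:local}

\subsection{Local models}
A separable extension of degree $p$ of $\FF((1/y))$ has \emph{conductor} $h$ if $dy$ has order $h-p-1$. This integer is positive and prime to $p$. Assume $h<2p$. A \emph{cap} is a uniformizer $t$, taken up to multiplication by an $h$-th root of unity, such that $t^{-p}+t^{h-p}$ belongs to $\FF^*y$ if $h<p$, or to $\FF^*y+\FF$ if $h>p$.

\begin{lemma}\label{lem:caps}
An extension of conductor $h<2p$ has exactly $\aut(h)$ caps.
\end{lemma}

\begin{proof}
The leading coefficient of $t$ is determined up to an $h$-th root of unity. Fix it and rescale $y$. In terms of an inverse uniformizer $v$ with this leading coefficient, we have $y=v^p+v^{p-h}+(\text{lower terms})$, up to a constant if $h>p$. We look for a substitution $v\mapsto v+\sum_{j\geq0}\delta_jv^{-j}$ removing the lower terms. The coefficient of $v^{p-h-1-j}$ gives an equation
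$$-h\,\delta_j+\delta_i^p=\text{polynomial in }\delta_0,\ldots,\delta_{j-1},$$
where $\delta_i^p$ is present only if $i=(h+1+j)/p-1$ is an integer. We have $i<j$ with three exceptions. For $(h,j)=(p-1,0)$ or $(2p-2,1)$ we have $i=j$, and the equation has $p$ solutions. For $(h,j)=(2p-1,0)$ we have $i=1$. In that case the equation for $j=1$ does not involve $\delta_0$, because $v^{1-p}=v\cdot v^{-p}$ and the substitution changes $v^{-p}$ by $O(v^{-2p})$. So it determines $\delta_1$, and then $\delta_0$ is determined.
\end{proof}

\subsection{Lifting to characteristic zero}
Let $K$ be an algebraic closure of the fraction field of the Witt vectors of $\FF$, with a compatible system of roots of unity lifting the $\zeta_j$. We write $R$ for the ring of integers of a finite extension, enlarged whenever needed. The \emph{collar} of the closed disc $|y|\leq1$ is the germ of the annuli $1<|y|<1+\delta$. We use the following standard facts; see~\cite{Mat,vdP,Ray94} and~\cite[\S6.3]{Ber}. The first two express Hensel's lemma for rings of overconvergent series with coefficients in $R$.
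\begin{itemize}
\item[(L1)] Finite étale algebras over $\FF((1/y))$ lift to finite étale covers of the collar. This functor is fully faithful, and its image contains the Galois covers of order prime to $p$.
\item[(L2)] A $G$-torsor over $\Gm$ that is tame at $0$ is the reduction of a unique germ of $G$-cover along the closed disc, branched at most at $0$. The monodromy at $0$ is preserved, and the restriction to the collar is given by (L1).
\item[(L3)] Remove from $\Aff^1_K$ closed discs contained in $r$ distinct residue classes of the unit disc. Galois covers of order prime to $p$ of the complement correspond, by reduction, to those of $\Aff^1_\FF$ minus $r$ points. The corresponding fundamental group is free on loops $\gamma_1,\ldots,\gamma_r$ around the discs, whose product is a large loop around all of them.
\end{itemize}
We need one more instance of Hensel's lemma.
\begin{itemize}
\item[(L4)] Let $f$ be $t^{h-p}$ times an overconvergent series in $1/t$ over $R$, with reduction $t^{-p}+t^{h-p}$. Then $f=\tilde t^{-p}+\tilde t^{h-p}$ for a unique $\tilde t=t(1+\delta)$, where $\delta$ is an overconvergent series in $1/t$ with reduction $0$.
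\end{itemize}
Indeed, the derivative of $(1+\delta)^{h-p}+t^{-h}(1+\delta)^{-p}$ at $\delta=0$ is a unit.

\subsection{The numbers $\nu_h(C)$}

\begin{lemma}\label{lem:nu}
The set $\Hom_h(C)$ is finite. The image of $\sum_\psi\psi(\gamma)$ in $\ZZ[H]$ is central, and it is independent of the numbering that defines $\rho_h$. The number $\aut(h)\nu_h(C)$ is an algebraic integer of $\QQ(\vartheta)$, and it vanishes unless $\ell$ divides $h$.
\end{lemma}

\begin{proof}
There are finitely many possible restrictions of $\psi$ to $\I$; fix one. By Krasner's lemma, the corresponding étale algebra is defined by monic polynomials with coefficients in $\FF[1/y]$. Lifts of these polynomials define a finite branched cover of $\{|y|>1\}\cup\{\infty\}$ extending the cover of the collar. Gluing it to the lifts (L2) gives covers of $\PP^1_K$ of degree $|G|$, branched within a fixed finite set. There are finitely many such covers. Each determines the underlying cover of $\psi$ by reduction, so $\Hom_h(C)$ is finite.

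The conjugates of $t$ other than $t$ have the form $t(1+\delta)$, where $\delta^{p-1}=ht^h$ to leading order. So the linear part of $\rho_h$ is the action on $t^{h/(p-1)}$. If $\epsilon^{h(p-1)}=1$, extend $t^{1/(p-1)}\mapsto\epsilon\,t^{1/(p-1)}$ to an automorphism of the separable closure. It rescales $y$, so it acts on $\I$ and on $\Pi$. It acts trivially on the tame quotient of $\I$ and preserves the monodromy at $0$. It conjugates $\rho_h$ by an affine map with linear part $\epsilon^{h}$, which is an arbitrary element of $\FF_p^*$. Translations are realized by conjugation in the wild subgroup of $\I$. Hence the element of $\ZZ[H]$ is independent of the numbering. Conjugating all $\psi$ by an element of $H$ amounts to a change of numbering, so the element is central.

Thus $\aut(h)\nu_h(C)$ is a value of the central character of $\vartheta$ on $\ZZ[H]$. Finally, the linear part of $\rho_h(\gamma)$ is the $h$-th power of a generator of $\FF_p^*$. So $\psi(\gamma)$ stabilizes $\xi$ only if $\ell$ divides $h$, and otherwise $\vartheta(\psi(\gamma))=0$.
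\end{proof}

\section{Differentials on the back-bone}\label{sec:backbone}

This section takes place in genus $0$ over $\FF$, and the group plays no role. A rational differential can be written as
$$\eta=d\phi+\Gamma_\eta(u^p)\,u^{p-1}du$$
with a unique rational function $\Gamma_\eta(w)$. This is the Cartier operator in linear form.

\begin{lemma}\label{lem:exact}
Let $k_i\geq1$ with $\sum_i(k_i+1)\leq p$. If $\prod_i(u-u_i)^{-k_i-1}du$ is exact, then all the $u_i$ are equal.
\end{lemma}

\begin{proof}
Write $\sum(k_i+1)=k+1$, and let $j$ be the number of distinct points. Integrating the partial fraction expansion gives a primitive of degree $k+1-j$. It vanishes to order $k$ at infinity because $k<p$. Hence $j=1$.
\end{proof}

\subsection{Types}
Fix $n\geq2$. A \emph{type} is a vector $\h=(h_1,\ldots,h_r)$ of positive integers, with $r\geq n$, such that
$$h_i>p\ \text{ for }i>n,\qquad \sum_{i=1}^r(p-1-h_i)=p-1.$$
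It is \emph{small} if $h_i<p$ for $i\leq n$ and $h_i<2p$ for $i>n$. Put
$$\eta=\prod_{i=1}^r(u-u_i)^{p-1-h_i}\,du.$$
Let $\Lambda(\h)$ be the locus of tuples of distinct $u_i\in\Aff^1$ such that $\Gamma_\eta=1$. It is empty if $p$ divides some $h_i$, since $\Gamma_\eta$ then has a pole. Otherwise put $d=\sum\lfloor h_i/p\rfloor$ and
$$E(w)=\prod_i(w-u_i^p)^{\lfloor h_i/p\rfloor},\qquad A(u)=E(u^p)\,\frac{\eta}{du}=\prod_i(u-u_i)^{b_i}=\sum_jA_ju^j.$$
Here $0\leq b_i\leq p-2$, and $A$ is monic of degree $pd+p-1$. So $\Lambda(\h)$ is cut out by the $d$ equations
\begin{equation}\label{for:eqs}
\sum_{j=0}^dA_{pj+p-1}\,w^j=E(w).
\end{equation}
For a small type, these are equivalent to the vanishing of the residues of $\eta$ at $u_{n+1},\ldots,u_r$. The next lemma is analogous to the smoothness of the moduli of Tango structures~\cite{Wak}.

\begin{lemma}\label{lem:dim}
The equations~\eqref{for:eqs} have independent differentials along $\Lambda(\h)$. In particular, the projection of $\Lambda(\h)$ to $(u_1,\ldots,u_n)\in\Aff^n$ is dominant only if $\h$ is small, and then it is generically finite.
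\end{lemma}

\begin{proof}
The coefficients of $E$ are $p$-th powers, so their differentials vanish. The derivatives $\partial A/\partial u_i$ span the polynomials of degree less than $\deg A$ that are divisible by $\prod_{b_i>0}(u-u_i)^{b_i-1}$. Let $j<d$. Since all $b_i<p$, Hermite interpolation gives a polynomial $\phi$ of degree less than $\deg A$ such that $u^{pj+p-1}-\phi'$ lies in this span. As $\phi'$ has no term of degree $-1$ modulo $p$, this tangent vector changes the $j$-th equation only. Hence $\Lambda(\h)$ is empty or smooth of dimension $r-d$. Finally $r-d\leq n$, with equality only for small types.
\end{proof}

We write $\deg(\h)$ for the degree of this projection, with the value $0$ if it is not dominant.

\subsection{A Bézout identity}
Let $\h$ be small, so that $d=r-n$. Put $k_i=h_i$ for $i\leq n$ and $k_i=h_i-p$ for $i>n$. Consider partitions $\pi$ of $\{1,\ldots,r\}$ in which $1,\ldots,n$ lie in different blocks. Letting the points of each block coincide turns $\eta$ into the differential of a type $\h_\pi$. For a block $J$ we set
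$$k_J+1=\sum_{i\in J}(k_i+1),\qquad \mu(J)=\prod_{j=1}^{|J|-1}(jp-k_J).$$
The entry of $\h_\pi$ at $J$ is $k_J$ if $J$ meets $\{1,\ldots,n\}$, and $k_J+p$ otherwise.

\begin{lemma}\label{lem:bezout}
We have $\displaystyle d!\,p^d=\sum_\pi\deg(\h_\pi)\prod_{J\in\pi}\mu(J)$.
\end{lemma}

\begin{proof}
The equations~\eqref{for:eqs} are homogeneous of degrees $p,2p,\ldots,dp$ and define a subscheme $V\subset\Aff^r$. Consider a point of $V$ with $u_1=\cdots=u_n=0$. If some $u_i\neq0$, then $\eta$ has a pole away from $0$ and $\infty$. It must then vanish to order at least $p$ at $0$, which contradicts $\Gamma_\eta(0)=1$. Hence $V\to\Aff^n$ is finite and flat of degree $d!\,p^d$. The components of $V$ are the closures of the dominant components of the $\Lambda(\h_\pi)$. For these $\h_\pi$ is small by Lemma~\ref{lem:dim}, so all $k_J<p$. It remains to show that their multiplicity is $\prod\mu(J)$.

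In each block let $z_J$ be the point with smallest index, and put $\delta_i=u_i-z_J$ for $i\in J$. Let $\mathrm{Res}_J$ be the sum of the residues at the points of $J$. Exact forms have no residues, so
$$\mathrm{Res}_J\,(u-z_J)^{pj}\eta=\mathrm{Res}_J\,(w-z_J^p)^j\,\Gamma_\eta\,dw.$$
Now $\Gamma_\eta-1$ vanishes at infinity and has denominator $E=\prod_{i>n}(w-u_i^p)$. Therefore the ideal of $V$ is locally generated by these residues, for all $J$ and $0\leq j<|J\setminus\{1,\ldots,n\}|$.

Put $\eta_J=\prod_{i\in J}(u-u_i)^{-k_i-1}du$. Near the points of $J$, the form $\eta$ is a unit times $(u-z_J)^p\eta_J$ if $J$ meets $\{1,\ldots,n\}$, and a unit times $\eta_J$ otherwise. So there are two kinds of generators.

The first are the $\mathrm{Res}_J\,\eta$, for the blocks disjoint from $\{1,\ldots,n\}$. At $\delta=0$ they are the equations of $\Lambda(\h_\pi)$. By Lemma~\ref{lem:dim}, together with the variables $\delta_i$ they form a regular system of parameters of $\Aff^r$ along the component.

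The second have the form $\mathrm{Res}_J(\text{unit}\cdot(u-z_J)^{pj}\eta_J)$, for all $J$ and $1\leq j<|J|$. Up to a unit and terms of higher order in $\delta$, such a generator equals $\tau_{jp-k_J}$, where
$$\tau_a=[T^a]\prod_{i\in J}(1-\delta_iT)^{-k_i-1}$$
is homogeneous of degree $a$. At a common zero of these $|J|-1$ polynomials we have $\Gamma_{\eta_J}=O(w^{-|J|-1})$ at infinity. The denominator of $\Gamma_{\eta_J}$ has degree at most $|J|$, so $\eta_J$ is exact, and all $\delta_i$ vanish by Lemma~\ref{lem:exact}.

Thus the initial forms of the generators form a regular sequence, and the multiplicity is the product of their degrees.
\end{proof}

\subsection{Generating series}
Consider the polynomials
$$P=X^p-p\sum_{k=1}^{p-1}W_kX^{p-1-k}$$
in characteristic $0$. Put $U=P^{1/p}$ and expand $X=U+\sum_{k\geq1}F_kU^{-k}$. Lagrange inversion gives
\begin{equation}\label{for:flat}
F_k=-\frac1k[X^{-1}]P^{k/p}=\sum_{b\geq1}\frac1{b!}\prod_{j=1}^{b-1}(jp-k)\sum_{\sum(k_i+1)=k+1}W_{k_1}\cdots W_{k_b}.
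\end{equation}
Coefficients in $X$ are always taken at infinity. The functions $F_1,\ldots,F_{p-1}$ are coordinates on the space of these polynomials. They are the flat coordinates of the $A_{p-1}$ singularity~\cite{Dub}.

\begin{proposition}\label{prop:series}
For $0<h_1,\ldots,h_n<p$ we have
$$
p^n\sum_{\h}\frac{\deg(\h)}{(r-n)!}\prod_{i>n}F_{h_i-p}=[X^{-1}]\ \frac1P\prod_{i=1}^n\Big(-\frac{\partial P}{\partial F_{h_i}}\Big),
$$
where the sum is over the small types starting with $h_1,\ldots,h_n$.
\end{proposition}

\begin{proof}
Write the left-hand side as $p^n\Sigma(h_1,\ldots,h_n)$. Multiply Lemma~\ref{lem:bezout} by $\frac{1}{d!}\prod_{i>n}W_{k_i}$ and sum over the small types starting with $h_1,\ldots,h_n$. On the left we recognize the geometric series for $1/P$. On the right, by~\eqref{for:flat}, a block disjoint from $\{1,\ldots,n\}$ contributes $F_{k_J}$, and the block of $i\leq n$ contributes $\partial F_{k_J}/\partial W_{h_i}$. Therefore
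$$[X^{-1}]\ \frac1P\prod_{i=1}^nX^{p-1-h_i}=\sum_{0<h_1',\ldots,h_n'<p}\Sigma(h_1',\ldots,h_n')\prod_{i=1}^n\frac{\partial F_{h_i'}}{\partial W_{h_i}}.$$
Since $pX^{p-1-h}=-\partial P/\partial W_h$, the chain rule finishes the proof.
\end{proof}

\section{Reduction of Hurwitz numbers}\label{sec:reduction}

From now on $P$ is the polynomial with coordinates $F_k=\nu_{p+k}$. Terms $U^{-k}$ with $k\geq p$ do not affect the polynomial part of $U^h$ for $h\leq p$, so $P=\Phi_p$ and $\Phi_h$ is the polynomial part of $P^{h/p}$. For a non-trivial $p$-regular class $C$ we put
$$Q_C=-\sum_{h=1}^{p-1}\nu_h(C)\,\frac{\partial P}{\partial F_h},$$
a polynomial of degree at most $p-2$. Let $\Psi$ be the class function on $G$ that vanishes on $p$-regular elements and satisfies $\Psi(xc)=\vartheta(c)$, with $x,c$ as in (B2). Define
$$\Hur(C_1,\ldots,C_n)=\frac1{|G|}\sum_{g_i\in C_i}\frac{\Psi(g_1\cdots g_n)}{\vartheta(1)}.$$
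The goal of this section is the following formula.

\begin{proposition}\label{prop:main}
For $n\geq2$ and non-trivial $p$-regular classes $C_i$,
$$\Hur(C_1,\ldots,C_n)=\frac{p-1}{p\,|N|}\,[X^{-1}]\,\frac{Q_{C_1}\cdots Q_{C_n}}{P}.$$
\end{proposition}

Choose $q_1,\ldots,q_n\in R$ whose residues $\bar q_i$ are algebraically independent over the prime field. Consider the $G$-covers $Y\to\PP^1_K$, connected or not, with monodromy in $C_i$ at $q_i$, with $p$-singular monodromy at $\infty$, and unramified elsewhere. By Riemann's existence theorem, $\Hur(C_1,\ldots,C_n)$ counts them. Each has weight $1/|\Aut\,Y|$ times the value of $\Psi/\vartheta(1)$ on a large loop.

\subsection{Shape of the stable reduction}
Let $\Y$ be the stable model of $Y$ marked by its ramification points. The special fiber of $\Y/G$ is a tree of projective lines. One of them, the \emph{back-bone}, is the reduction of $\PP^1_R$. A \emph{tail} is any other component that has exactly one node. We apply to each connected component of $Y$ the following results of Raynaud, in the form of~\cite[Lemma~1.4]{Wew}.
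\begin{itemize}
\item[(R1)] Each $q_i$ specializes to a tail, and $\infty$ does not. Above a tail the cover is separable, wild at the node, tame at the specialization of a $q_i$, and étale elsewhere.
\item[(R2)] Above any other component, the components have inertia groups of order $p$. Each is purely inseparable of degree $p$ over a Galois cover of order prime to $p$, which is branched only at the nodes and at the specialization of $\infty$.
\end{itemize}
Nodes lie above nodes, since an element exchanging the two branches of a node would have a fixed point in the corresponding annulus. By (R2) and stability, a component that is not a tail has at least three special points.

\begin{lemma}\label{lem:shape}
Every component other than the back-bone is a tail. Number the tails so that $q_i$ specializes to the $i$-th one for $i\leq n$. Then their conductors form a small type.
\end{lemma}

\begin{proof}
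Root the tree at the component containing the specialization of $\infty$. Each component $v$ has a coordinate $y_v$, which is an affine function of $y$.

Suppose that $v$ is not a tail. The components above $v$ with inertia group $D$ form one $H$-orbit. Their image in $\Y/H$ is a line with a coordinate $u$ such that $u^p=\bar y_v$. Let $\eta_v$ be the leading term of $dy$ along this line. We claim that $\Gamma_{\eta_v}$ is constant. In the completed local ring of the line, lift $u$ and write $y_v=\sum_{j=0}^{p-1}\phi_j(u^p)u^j$, where $\phi_0(w)$ reduces to $w$. In the basis $du,\ldots,u^{p-1}du$ over the functions of $u^p$, the last coordinate of $dy_v$ is $p\,\phi_0'(u^p)$. Since $\phi_0'$ reduces to $1$, the claim follows.

For such $v$, let $h_v-p-1$ be the order of $\eta_v$ at $u=\infty$. For a tail, let $h_v$ be the conductor of the degree $p$ extension given by the branch of $\Y/H$ that meets the line above its parent. At the root we have $h_v=0$, since $y$ has a pole of order $p$. The form $dy$ has no zero or pole away from the fibers of the branch points. Hence its orders on the two branches of a node add up to $-2$, and up to a scalar
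\begin{equation}\label{for:local}
\eta_v=\prod_{v'}(u-u_{v'})^{p-1-h_{v'}}du,\qquad \sum_{v'}(p-1-h_{v'})=p-1-h_v,
\end{equation}
where $v'$ runs over the children of $v$.

For a tail we have $h_v>0$. If it contains no $q_i$, then on a component above it $d\bar y_v$ has zeros and poles only at the nodes. The order plus one at each node is the same positive multiple of $h_v-p$, so stability gives $h_v>p$. By~\eqref{for:local} and induction, for $v$ different from the root we have $h_v>p$ if the subtree of $v$ contains no $q_i$, and $h_v>0$ if it contains one.

At the root, $\eta_v\sim u^{p-1}du$ at infinity, so $\Gamma_{\eta_v}=1$ and $\eta_v$ has no zero of order $p$ or more. If the root were not the back-bone, then the subtree of one child would contain all the $q_i$. By stability there would be another child, and~\eqref{for:local} would give a zero of order greater than $p$. So the root is the back-bone. Its children define a type $\h$ and a point of $\Lambda(\h)$ with $u_i^p=\bar q_i$ for $i\leq n$. By the choice of the $q_i$ and Lemma~\ref{lem:dim}, the type is small.

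Finally, suppose that a child $v$ of the root is not a tail. As $h_v>0$, the constant $\Gamma_{\eta_v}$ is zero, so $\eta_v$ is exact. If a child $v'$ of $v$ leads to some $q_i$, divide $\eta_v$ by $(u-u_{v'})^p$. Since $\h$ is small, we obtain an exact form as in Lemma~\ref{lem:exact}. Thus $v$ has a single child, which contradicts stability.
\end{proof}

\subsection{Auxiliary rational functions}
For a small type $\h$, let $\cA(\h)$ be the set of tuples $(f,u_1,\ldots,u_r)$ as follows. The $u_i\in K$ are integral with distinct residues, $u_1=0$, and $f\in K(u)$ satisfies
$$df=p\prod_{i=1}^r(u-u_i)^{p-1-h_i}du,\qquad f(u_i)=q_i\ \text{ for }i\leq n.$$
The $p$-th roots of unity act on $\cA(\h)$ by rescaling $u$.

\begin{lemma}\label{lem:count}
We have $|\cA(\h)|=p^{n-1}\deg(\h)$.
\end{lemma}

\begin{proof}
The finite poles of $\eta$ have order at most $p$. So termwise integration gives $f=u^p+b+p\phi$, where $\phi$ has integral coefficients. The $r$ unknowns $b,u_2,\ldots,u_r$ are subject to $r$ equations: $r-n$ residues vanish, and $f(u_i)=q_i$ for $i\leq n$. Their reductions are the equations of $\Lambda(\h)$, together with $b=\bar q_1$ and $u_i^p=\bar q_i-\bar q_1$ for $2\leq i\leq n$. As $\Lambda(\h)$ is invariant under translation, this scheme has length $p^{n-1}\deg(\h)$. A complete intersection with finite special fiber is flat along that fiber. So this length is the number of solutions counted with multiplicity.

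The solutions are simple. For a first order deformation, the function $\dot f/f'$ has no pole on $\PP^1$, and its value at $u_i$ is $-\dot u_i$. It is thus constant, and it vanishes because $\dot u_1=0$.
\end{proof}

\begin{lemma}\label{lem:aux}
Let $f\in\cA(\h)$. There are closed discs $\Delta_i'\ni u_i$ and $\Delta_i$, with complements $\Omega'$ and $\Omega$ in the affine line, with the following properties.
\begin{enumerate}
\item Near $\Delta_i'$ we have $f=y_i+s_i^p(t^{-p}+t^{h_i-p})$ in a suitable coordinate $t$, where $\Delta_i'=\{|t|\geq1\}$ and $\Delta_i=\{|y-y_i|\leq|s_i|^p\}$.
\item The map $f\colon\Omega'\to\Omega$ is finite étale of degree $p$, and its monodromy group is contained in a conjugate of $\AGL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $f$ in $v=u-u_i$, and let $y_i$ be the constant term. The coefficients are integral and reduce to those of $\bar y_i+v^p$. Those with index prime to $p$ are divisible by $p$. The lowest term of $f-y_i$ is $p\,c\,v^{p-h_i}$ with $c$ a unit. Choose $s_i$ with $s_i^{h_i}=pc$ and put $v=s_i/t$. Then $(f-y_i)/s_i^p$ reduces to $t^{-p}+t^{h_i-p}$, and (L4) gives~(1). The term $v^p$ dominates $f-y_i$ on $|s_i|<|v|<1$. Hence $\Omega'\to\Omega$ is finite of degree $p$, and it is étale by the formula for $df$.

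The complement of the diagonal in $\Omega'\times_\Omega\Omega'$ has degree $p-1$ over $\Omega'$, so (L3) applies to its Galois closure. Substituting $u'=u+(-p)^{1/(p-1)}\delta$ in $f(u')=f(u)$ shows that its reduction is the Kummer cover $\delta^{p-1}=\bar\eta/du$. Therefore only the identity of the monodromy group fixes two points. This group then has order at most $p(p-1)$, so its Sylow $p$-subgroup is normal.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}
Fix a small type $\h$. A \emph{decorated cover} is a cover $Y$ of this type, with an ordering of its last $r-n$ tails and a cap for each tail. For $i\leq n$, the coordinate on the tail is centered at $q_i$.

We first attach an auxiliary function to a decorated cover. The tails correspond to closed discs $\Delta_i$; let $\Omega$ be their complement in the affine line. The points of $Y$ above $\Omega$ that specialize to components with inertia group $D$ form an $N$-torsor $Y_N$, which induces $Y|_\Omega$. By (L2), the degree $p$ cover $Y_N/H$ restricts on the $i$-th collar to the lift of an extension of conductor $h_i$. Lift the affine coordinate given by the cap. By (L1), the cap identifies this restriction with the map $t^{-p}+t^{h_i-p}$ on $1-\delta<|t|<1$. We glue the disc $\{|t|>1-\delta\}\cup\{\infty\}$ along this annulus. By (L4), the result does not depend on the lift of the coordinate.

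After adding the point above $y=\infty$, we get a projective curve with a function $f$. It has good reduction, equal to the line above the back-bone in the proof of Lemma~\ref{lem:shape}. The form $df$ has order $-p-1$ at the added point, order $p-1-h_i$ at the point $t=\infty$ of the $i$-th disc, and no other zero or pole. So $f$ is an element of $\cA(\h)$, with a coordinate $u$ defined up to a $p$-th root of unity.

Conversely, fix $f\in\cA(\h)$, with $\Omega$ and $\Omega'$ as in Lemma~\ref{lem:aux}. Giving a decorated cover with auxiliary function $f$ is equivalent to giving:
\begin{itemize}
\item an $N$-torsor $Y_N$ on $\Omega$, with an isomorphism $Y_N/H\simeq\Omega'$ over $\Omega$;
\item for each $i$, an extension of the induced $G$-torsor across $\Delta_i$ by a lift (L2), with monodromy in $C_i$ if $i\leq n$ and unramified if $i>n$.
\end{itemize}
Indeed, these data glue to a cover $Y$, which is algebraic by rigid GAGA and has $p$-singular monodromy at $\infty$. The torsor $Y_N$ is the one defined above, because $f$ has inseparable reduction. The components of the reduction above $\Delta_i$ have positive genus if $i>n$, since $h_i>p$. If $i\leq n$, they are stable when marked by the points above $0$ and $\infty$, since $h_i>0$. In both cases they appear in the stable model of $Y$. By Lemma~\ref{lem:shape} and~\eqref{for:local}, the tails of $Y$ are exactly the $\Delta_i$. The caps are read from $f$. So the two constructions are mutually inverse.

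We count these data by their monodromy, using a base point in $\Omega$ and paths to the collars as in (L3). There are $p(p-1)$ bijections between the fiber of $\Omega'$ and $N/H$ that make the monodromy $\rho$ affine. Fix one of them. A lift of $\rho$ to $N=D\rtimes H$ is the same as a lift of its linear part to $H$. By (L3), this amounts to independent lifts of $\rho$ on the $r$ collars. These local lifts factor through $\I$ by (L1). A local lift together with an extension across $\Delta_i$ is an element $\psi_i\in\Hom_{h_i}(C_i)$, where $C_i=\{1\}$ for $i>n$.

The value of $\Psi$ on the large loop is $\vartheta(\psi_1(\gamma)\cdots\psi_r(\gamma))$. By Lemma~\ref{lem:nu}, each sum over $\psi_i$ acts as a scalar in the representation $\vartheta$. Dividing by the conjugation action of $N$, we find that the weighted number of decorated covers with auxiliary function $f$ is
$$\frac{p(p-1)}{|N|}\prod_{i=1}^r\aut(h_i)\,\nu_{h_i}(C_i).$$

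By Lemma~\ref{lem:count}, the weighted number of auxiliary functions is $p^{n-2}\deg(\h)$. By Lemma~\ref{lem:caps}, each cover has $(r-n)!\prod\aut(h_i)$ decorations. Therefore
$$\Hur(C_1,\ldots,C_n)=\frac{p-1}{p\,|N|}\;p^n\sum_{\h}\frac{\deg(\h)}{(r-n)!}\prod_{i\leq n}\nu_{h_i}(C_i)\prod_{i>n}\nu_{h_i},$$
and Proposition~\ref{prop:series} gives the result.\qed

\section{The polynomial of a block}\label{sec:block}

We now prove Theorems~\ref{thm1} and~\ref{thm2}.

\subsection{Integrality}
Give $X$ weight $1$ and $F_k$ weight $k+1$, so that $P$ is homogeneous of weight $p$. Then $F_{p-2}$ enters $P$ only through the term $-pF_{p-2}X$. The rest of $P$ is the polynomial part of $U^p$, computed from~\eqref{for:X} with the term $k=p-2$ removed. Inverting such a series introduces no denominators. By Lemma~\ref{lem:nu}, the coefficients of $P$ are thus algebraic integers of $\QQ(\vartheta)$.

By the same lemma, $\nu_{p+k}=0$ unless $\ell$ divides $k+1$. Hence $X^{\ell-1}P(X)=S(X^\ell)$ for a monic polynomial $S$ of degree $e+1$. In the same way, $Q_C$ is a polynomial in $\lambda=X^\ell$ over $\QQ(\vartheta)$, and so is $\Phi_h$ when $\ell$ divides $h$. For any polynomial $Q$ in $\lambda$ we have $[X^{-1}]\,Q/P=[\lambda^{-1}]\,Q/S$.

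\subsection{Comparison of two algebras}
Put $\omega_v(C)=|C|\chi_v(C)/\chi_v(1)$. By (B2), $\Psi$ is, up to sign, the restriction of a character of $B$ to the $p$-singular elements. By block orthogonality it is orthogonal to the characters outside $B$. Its scalar product with the sum of the characters carried by $v$ is
$$\varepsilon_v\,\frac{p-1}{|N|}\sum_{c\in Z'}|\vartheta(c)|^2=\varepsilon_v\,\frac{(p-1)\,|Z'|\,\vartheta(1)}{|N|\,\xi(1)}.$$
Frobenius' formula therefore gives
$$\Hur(C_1,\ldots,C_n)=\frac{p-1}{p\,|N|\,\kappa}\sum_v\varepsilon_v\chi_v(1)\prod_i\omega_v(C_i).$$
Comparing with Proposition~\ref{prop:main}, we obtain for $n\geq2$
\begin{equation}\label{for:key}
\sum_v\varepsilon_v\chi_v(1)\prod_{i=1}^n\omega_v(C_i)=\kappa\,[\lambda^{-1}]\,\frac{Q_{C_1}\cdots Q_{C_n}}{S}.
\end{equation}
This also holds for $n=0$ and $n=1$. There the left side vanishes by (B3), and the right side vanishes for degree reasons.

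Introduce a variable $x_C$ for each non-trivial $p$-regular class, and consider the algebra morphisms
$$\CC^{e+1}\xleftarrow{\ \omega\ }\CC[x_C]\xrightarrow{\ Q\ }\CC[\lambda]/(S),\qquad \omega(x_C)=(\omega_v(C))_v,\quad Q(x_C)=Q_C.$$
By (B3) and $e\geq2$, no two of the $\chi_v$ are proportional on $p$-regular elements. So the points $(\omega_v(C))_C$ are distinct, and $\omega$ is surjective.

If $Q(a)=0$, then~\eqref{for:key} gives $\sum_v\varepsilon_v\chi_v(1)\,\omega_v(a)\,\omega_v(b)=0$ for all $b$, whence $\omega(a)=0$. Thus the image of $Q$ surjects onto $\CC^{e+1}$. But $\CC[\lambda]/(S)$ has dimension $e+1$. Therefore $Q$ is surjective, and we get an isomorphism $\CC[\lambda]/(S)\simeq\CC^{e+1}$. In other words, $S$ has simple roots $\lambda_v$ indexed by the vertices, with
\begin{equation}\label{for:QC}
Q_C(\lambda_v)=\omega_v(C).
\end{equation}

Applying~\eqref{for:key} to the idempotent of $v$ gives $\varepsilon_v\chi_v(1)=\kappa/S'(\lambda_v)$, which is~\eqref{for:thm1}. As $Q$ is surjective and defined over $\QQ(\vartheta)$, we have $\lambda=Q(a)$ for a polynomial $a$ with coefficients in $\QQ(\vartheta)$. The value of $a$ on the class sums is the required element $\mathsf z$. This proves Theorem~\ref{thm1} and the first part of Theorem~\ref{thm2}.

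Finally, differentiate $F_h=-\frac1h[X^{-1}]P^{h/p}$ in the direction $-Q_C$. Since $\deg Q_C\leq p-2$, we get
$$\nu_h(C)=\frac1p[X^{-1}]\frac{P^{h/p}\,Q_C}{P}=\frac1p[X^{-1}]\frac{\Phi_h\,Q_C}{P}.$$
If $\ell$ divides $h$, we evaluate this by residues using~\eqref{for:thm1} and~\eqref{for:QC}, and obtain~\eqref{for:thm2}. Otherwise $\nu_h(C)=0$ by Lemma~\ref{lem:nu}.\qed

\section{The symmetric group and virtual volumes}

Here we deduce Theorem~\ref{thm3}. For $G=S_p$ we have $N=\AGL$, $\ell=1$ and $\kappa=(p-1)!$. The principal block consists of the exterior powers $\chi_0,\ldots,\chi_{p-1}$ of the standard representation, and $\varepsilon_i=(-1)^i$. Put $c_i=(p-1)/2-i$. The sum of the transpositions acts on $\chi_i$ by $pc_i$. If $C_\beta$ is the class of cycle type $\beta$, the characteristic polynomial on the standard representation gives
\begin{equation}\label{for:hooks}
\sum_i(-1)^i\chi_i(C_\beta)\exp(c_iz)=z^{m-1}\,\frac{\prod_j\beta_j\,\cS(\beta_jz)}{\cS(z)}.
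\end{equation}

\subsection{Identification of the polynomial}
An element of $\Hom_h(C)$ is a degree $p$ cover $f\colon E\to\PP^1$ with a uniformizer $t$ at its pole $x$ such that $f=t^{-p}+t^{h-p}$.

For $C=C_\beta$ and $h<p$, the Riemann--Hurwitz formula gives $h=2g-1+m$, and the divisor of $f$ determines it up to scaling. For an étale cover of $\Aff^1$ with $h>p$, we get $h=p+2g-1$. In this case $df$ is determined by $(E,x)$ up to scaling. So $f$ is determined up to affine maps, because a curve of positive genus has no function of degree one.

By Lemma~\ref{lem:caps}, each pointed curve has $h\,\aut(h)$ suitable uniformizers, and its automorphism group permutes them freely. Thus
\begin{equation}\label{for:numass}
\nu_{p+2g-1}=(p+2g-1)\Mass_g(p),\qquad \nu_k(C_\beta)=\frac{k\,\Mass_g(\beta)}{|\Aut(\beta)|},
\end{equation}
where $k=2g-1+m$ and $\Aut(\beta)$ permutes equal parts. The numbers $\nu_h$ and $\nu_h(C_\beta)$ that do not correspond to a genus vanish.

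Let $C$ be the class of transpositions. Then $m=p-1$, so $h<p$ forces $g=0$ and $h=p-2$. The only such cover is $u^p+u^2$ up to scalings, and it has $p-2$ automorphisms. Hence $\nu_{p-2}(C)=1$ and $Q_C=-\partial P/\partial F_{p-2}=pX$. By~\eqref{for:QC} we get $\lambda_i=c_i$, that is $P=\prod_i(X-c_i)$.

\subsection{The two recursions}
Put $z=1/U$, so that $zX=\F_p(z)+O(z^{p+1})$. The partial fraction expansion of $1/P$ and~\eqref{for:hooks} for the trivial class give
$$[X^{-1}]\frac{X^{p+2g-1}}{P}=\frac{(p+2g-1)!}{(p-1)!}\,[z^{2g}]\,\cS^{p-1}.$$
As $P=U^p$, integration by parts turns the left side into $\frac{p}{p+2g}[U^p]X^{p+2g}$. This proves~\eqref{for:thm31}.

Taking polynomial parts in the expansion of $X^k$ in powers of $U$ gives
$$X^k=\sum_{j=0}^k\big([z^{k-j}]\,\F_p^{\,k}\big)\,\Phi_j(X).$$
Apply to this identity the functional $\phi\mapsto\sum_i(-1)^i\chi_i(C_\beta)\phi(c_i)/\prod_j\beta_j$. By~\eqref{for:hooks}, it sends $X^k$ to the right side of~\eqref{for:thm32}, and it sends $\Phi_0=1$ to $0$. For $j\geq1$ it sends $\Phi_j$ to $|\Aut(\beta)|\,\nu_j(C_\beta)$, by~\eqref{for:thm2} and the formula $|C_\beta|=p!/(|\Aut(\beta)|\prod\beta_j)$. With~\eqref{for:numass}, this proves~\eqref{for:thm32}.

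\subsection{Constant terms}
Expand the left side of~\eqref{for:thm31} in powers of $\F_p-1$. For $g\geq1$ we obtain
\begin{multline*}
(p+2g)(p+2g-1)\Mass_g(p)+\sum_{r\geq2}\binom{p+2g}{r}[z^{2g}](\F_p-1)^r\\
=(p+1)\cdots(p+2g)\,[z^{2g}]\,\cS^{p-1}.
\end{multline*}
As polynomials in $p$, the binomial coefficients and the right side are divisible by $(p+2g)(p+2g-1)$. By induction on $g$, the number $\Mass_g(p)$ is a polynomial in $p$. Then~\eqref{for:thm32}, with $p=\sum\beta_j$, shows by induction that $\Mass_g(\beta)$ is a polynomial in $\beta$.

At $p=0$ and $\beta=0$, the two recursions become~\eqref{for:sau}. Since these identities determine the numbers $a_{g,m}$, the constant terms are $a_{g,0}$ and $a_{g,m}$. This completes the proof of Theorem~\ref{thm3}.\qed

\end{document}
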